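\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}

\title{A domination principle for ferromagnets\\ without reflection positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
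We study the question of whether the two-point function $G$ of a ferromagnet is
the Green function of a Markov chain.  An equivalent question is whether the
domination principle holds: for $f,g\ge 0$, if $Gf\le Gg$ on the support of $f$,
then $Gf\le Gg$ everywhere.  For the Ising model on an arbitrary graph, with
arbitrary ferromagnetic couplings, we prove that the hypothesis implies
$Gf\le 2Gg$.  Whether $2$ can be replaced by $1$ remains open.  The factor $2$ is
enough to extend three bounds associated with reflection positivity to all
translation-invariant Ising ferromagnets on $\Zd$ with finite correlation length,
with constants independent of the couplings.  These are an exponential tail bound
with the susceptibility as prefactor, Fisher's inequality without a logarithm,
and the Glimm--Jaffe bound on the renormalised coupling constant.  We answer the
question completely, and affirmatively, for one- and two-component spins whose
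potential is concave in $|\varphi|^2$, and for averaged Green functions in random
potentials that obey the FKG lattice condition.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The covariance of a Gaussian ferromagnet is the Green function of a random walk.
Much of the theory of interacting ferromagnets is concerned with how far this
description survives the interaction.  Let $J$ be the matrix of couplings and let
$G$ be the two-point function in zero field.  The description survives intact if
\begin{equation}
\label{e:OZ}
    G^{-1}=D-J-\Pi,
    \qquad \text{with $D$ diagonal and $\Pi_{xy}\ge 0$ for all $x,y$.}
\end{equation}
In this case $G$ is the Green function of a walk which jumps at rate $J+\Pi$, in
a deterministic potential.  Equation \eqref{e:OZ} asserts the positivity of the
self-energy, and in particular of the direct correlation function of Ornstein and
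Zernike.  For a translation-invariant model on a torus it implies that
\begin{equation}
\label{e:IR}
    \frac{1}{\hat G(k)}-\frac{1}{\hat G(0)}
    =\sum_x (J_{0x}+\Pi_{0x})(1-\cos k\cdot x)
    \ge \hat J(0)-\hat J(k).
\end{equation}
Thus it would yield the infrared bound of Fr\"ohlich, Simon and Spencer
\cite{FSS76} without their assumption of reflection positivity.

In 1975, Glimm and Jaffe \cite{GJ75a} proved positivity of the self-energy for
the continuum $\varphi^4$ theory.  For the Ising model on a general graph, to our
knowledge it is not known whether \eqref{e:OZ} holds, nor even whether
\begin{equation}
\label{e:M}
    (G^{-1})_{xy}\le 0 \qquad (x\neq y).
\end{equation}
The property \eqref{e:M} says that all partial correlations are nonnegative.  For
Gaussian measures it is equivalent to the FKG lattice condition \cite{KR83}; see
\cite{LUZ21} for the statistical theory of binary variables under that condition.
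For planar graphs, Lis \cite{Lis17} proved positivity of certain minors of the
matrix of boundary correlations.

When reflection positivity is absent, comparisons of $G$ with a random walk are
mostly confined to high dimensions and require a small parameter.  This applies
to the lace expansion \cite{Saka07,BHH21} and to the recent method of
\cite{DMPS26}.  Among the inequalities that hold on every graph, the closest to
our subject are the Griffiths inequality $G_{xy}\ge G_{xz}G_{zy}$, and the
inequality of Kozma and Nitzan \cite{KN24}, whose random-cluster version was
proved by Jiang, Lang and Sun \cite{JLS26}.  The latter bounds $G_{xy}$ below by
$\min_{z\in A}G_{zy}$ times the probability that $x$ is connected to the set $A$.
Both are partial substitutes for the decomposition of a walk at its first visit
to a set.

In this paper, we prove that such a first-visit decomposition exists, up to a
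factor $2$, for every Ising ferromagnet and every finite set $A$.  With the
factor $2$ replaced by $1$, the statement would be equivalent to \eqref{e:M}.
We do not remove the factor, so for the Ising model we prove neither \eqref{e:OZ}
nor the infrared bound.  We do obtain several other consequences of a random walk
representation, in all dimensions and uniformly up to the critical point.  For a
class of spin models and walks in which the self-interaction is attractive, we
prove \eqref{e:OZ} itself.

\subsection{The Ising model}

Let $\Lambda$ be a finite set, and let $J$ be a symmetric $\Lambda\times\Lambda$
matrix with nonnegative entries and zero diagonal.  The inverse temperature is
absorbed into $J$.  The Ising expectation on $\{-1,1\}^\Lambda$, and the
\emph{two-point function}, are defined by
\begin{equation}
    \pair{F}
    =\frac{\sum_\sigma F(\sigma)\,e^{\frac12\sum_{x,y}J_{xy}\sigma_x\sigma_y}}
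          {\sum_\sigma e^{\frac12\sum_{x,y}J_{xy}\sigma_x\sigma_y}},
    \qquad
    G_{xy}=\pair{\sigma_x\sigma_y}.
\end{equation}
By the Griffiths inequalities, $G_{xy}$ is nonnegative and increasing in $J$.
For countably infinite $\Lambda$ we use the free state, in which $G$ is the
increasing limit of the two-point functions of finite subsets.  For
$f:\Lambda\to[0,\infty)$, we write $(Gf)_x=\sum_y G_{xy}f_y$.

For $\Lambda=\Zd$ and translation-invariant $J$, we write $G(x)=G_{0x}$, and we
assume that the support of $J_{0,\cdot}$ spans $\R^d$.  The \emph{susceptibility}
is $\chi=\sum_x G(x)$.  Let
\begin{equation}
    \Wcal=\Big\{\mu\in\R^d:\ \sum_{x\in\Zd}G(x)e^{\mu\cdot x}<\infty\Big\}.
\end{equation}
This set is convex and symmetric.  It is bounded, because $G(nx)\ge G(x)^n$.
We call the model \emph{massive} if $\Wcal$ is a neighbourhood of the origin.
For finite-range $J$, this is the case at all temperatures above the critical one
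\cite{ABF87}.  For a massive model, we define
\begin{equation}
    |x|_*=\sup_{\mu\in\Wcal}\mu\cdot x,
    \qquad
    B_r=\{x\in\Zd:|x|_*\le r\}.
\end{equation}
The norm $|x|_*$ measures distance in units of the direction-dependent
correlation length $\xi$, and the cardinality $|B_1|$ is the \emph{correlation
volume}.  Finally, let
\begin{equation}
    U_4(x_1,x_2,x_3,x_4)
    =\pair{\sigma_{x_1}\sigma_{x_2}\sigma_{x_3}\sigma_{x_4}}
    -G_{x_1x_2}G_{x_3x_4}-G_{x_1x_3}G_{x_2x_4}-G_{x_1x_4}G_{x_2x_3},
\end{equation}
and let $\chi_4=\sum_{x,y,z}|U_4(0,x,y,z)|$.

\subsection{Attractive models}
\label{sec:attractive}

Let $\Lambda$ be finite and let $J$ be as above.  We fix $a\in\R^\Lambda$ such
that $\diag(a)-J$ is positive definite, and consider two further models.

\smallskip\noindent
\emph{Random potential.}
Let $V=(V_x)_{x\in\Lambda}$ be a bounded random vector with $V_x\ge a_x$.  We
assume that it obeys the FKG lattice condition, i.e., that it has a density $p$
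with respect to a product measure, with $p(v\vee v')p(v\wedge v')\ge p(v)p(v')$.
Independent potentials are a special case.  The \emph{averaged Green function} is
\begin{equation}
\label{e:Gann}
    G=\Ex\,(\diag(V)-J)^{-1}.
\end{equation}

\smallskip\noindent
\emph{Spins with concave potential.}
Let $n\in\{1,2\}$, let $\varphi_x\in\R^n$, and let $\tau_x=\frac12|\varphi_x|^2$.
For each $x$, let $U_x\in C^2([0,\infty))$ be concave, with $U_x'\ge a_x$ and with
$U_x''$ bounded.  We define
\begin{equation}
\label{e:Gspin}
    G_{xy}
    =\frac{\int \varphi^1_x\varphi^1_y\,
       e^{\frac12\sum_{u,v}J_{uv}\varphi_u\cdot\varphi_v-\sum_u U_u(\tau_u)}\,d\varphi}
          {\int e^{\frac12\sum_{u,v}J_{uv}\varphi_u\cdot\varphi_v-\sum_u U_u(\tau_u)}\,d\varphi}.
\end{equation}
This class includes free fields with a soft pinning at zero, such as
$e^{-U(\tau)}=e^{-a\tau}(1+be^{-c\tau})$ with $b,c>0$.  It does not include the
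$\varphi^4$ model, whose potential is convex in $\tau$.

\subsection{Main results}

Our first theorem makes no assumption on the graph or on the temperature.

\begin{theorem}
\label{thm:dom}
Let $G$ be the two-point function of an Ising ferromagnet on a finite or
countable set $\Lambda$.  Let $g:\Lambda\to[0,\infty)$ be such that $Gg$ is
finite.
\begin{enumerate}
\item[(i)] (Domination.)
If $f:\Lambda\to[0,\infty)$ obeys $Gf\le Gg$ on $\supp f$, then
\begin{equation}
\label{e:dom}
    Gf\le 2\,Gg \quad\text{on $\Lambda$.}
\end{equation}
\item[(ii)] (Balayage.)
For every finite $A\subset\Lambda$ there is an $f\ge0$, supported in $A$, with
\begin{equation}
\label{e:bal}
    Gf\ge Gg \quad\text{on $A$},
    \qquad
    Gf\le 2\,Gg \quad\text{on $\Lambda$.}
\end{equation}
\end{enumerate}
\end{theorem}

For $g=\delta_x$, part (ii) provides weights $f_z$, depending only on $x$ and
$A$, such that
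\begin{equation}
    G_{xy}\ge \tfrac12\sum_{z\in A}f_z\,G_{zy}\quad(y\in\Lambda),
    \qquad
    G_{xy}\le \sum_{z\in A}f_z\,G_{zy}\quad(y\in A).
\end{equation}
These weights play the role of the hitting distribution of $A$ from $x$.

The second theorem is an application to $\Zd$.  It requires no reflection
symmetry, and its constants do not depend on $J$.

\begin{theorem}
\label{thm:Zd}
Let $d\ge1$, and consider a massive translation-invariant Ising ferromagnet on
$\Zd$.  For all $\mu\in\Wcal$ and $t\ge 0$,
\begin{equation}
\label{e:tail}
    \sum_{x:\,\mu\cdot x\ge t}G(x)\le 9\,\chi\,e^{-t}.
\end{equation}
There is a constant $C_d$, depending only on $d$, such that
\begin{align}
\label{e:fisher}
    \chi\le\sum_{x\in\Zd}e^{|x|_*/2}\,G(x)&\le C_d\sum_{x\in B_2}G(x),
    \\
\label{e:GJ}
    \chi_4&\le C_d\,\chi^2\,|B_1|.
\end{align}
\end{theorem}

The point of \eqref{e:tail} is its prefactor.  The Griffiths inequality gives
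$G(x)\le e^{-|x|_*}$, and this leads to a prefactor of order $\xi^d$ in place of
$\chi$.  For reflection positive models, and $\mu$ along a coordinate axis, the
prefactor $\chi$ is a consequence of the spectral representation (see, e.g.,
\cite{FFS92}).

By \eqref{e:fisher}, one correlation volume carries a fixed fraction of the
susceptibility.  Since $G$ is at most its value at the critical point, this is
Fisher's inequality $\gamma\le(2-\eta)\nu$ \cite{Fish69} with only a constant
lost.  It also shows that the correlation length of each finite order $p$ is at
most a multiple of $\xi$.  The inequality \eqref{e:GJ} states that the
renormalised coupling constant is bounded in terms of the dimension alone.  It
extends the bound of Glimm and Jaffe \cite{GJ75b}, and corresponds to the
hyperscaling inequality $2\Delta_4-\gamma\le d\nu$.

For the attractive models there is no loss of a constant.

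\begin{theorem}
\label{thm:exact}
Let $G$ be given by \eqref{e:Gann} or by \eqref{e:Gspin}.  Then \eqref{e:OZ}
holds.  Consequently \eqref{e:dom}--\eqref{e:bal} hold with $2$ replaced by $1$,
and \eqref{e:IR} holds for every translation-invariant model of either type on a
torus.
\end{theorem}

\subsection{Organisation}

In Section~\ref{sec:currents}, we prove a quadratic inequality for the Ising
two-point function.  Its input is a bound of Aizenman and Duminil-Copin
\cite[Proposition~A.3]{AD21} on the probability that a double-current cluster
contains two given points.  We include a proof of their bound for general graphs.
Second-moment arguments of this type normally serve to bound a hitting
probability below by a capacity.  This is done in \cite{BPP95} for Markov chains,
where the same factor $2$ occurs; for random currents, see \cite{AD21}, and
\cite{LMX26} together with the work of Huang discussed there.  We use the
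argument in the opposite direction: a hitting probability is at most $1$, and
this constrains $G$.

Theorems~\ref{thm:dom} and \ref{thm:Zd} are proved in Sections~\ref{sec:pfdom}
and \ref{sec:pfZd}, respectively.

Theorem~\ref{thm:exact} is proved in Section~\ref{sec:pfexact}, which is
independent of Section~\ref{sec:currents}.  We write the logarithm of the weight
of a walk as a double integral over time intervals, as in the continuous-time
lace expansion of Brydges, Helmuth and Holmes \cite{BHH21}.  When the integrand is
nonnegative, the intervals can be grouped into clusters to produce a renewal
equation, as is done for the polaron in \cite{MV20,Polz23}.  The result is an
analogue for walks of Kaluza's theorem on log-convex sequences \cite{Kalu28}, and
it needs no small parameter.

\subsection{Discussion}

\subsubsection{The constant in Theorem~\ref{thm:dom}}

The Ising model is a borderline case for \eqref{e:M}.  Consider the
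random-cluster model with parameters $p,q$ on the cycle $1,2,3,4$, and let $G$ be
its connection probability.  With $t=p/(p+q(1-p))$,
\begin{equation}
    G_{12}=\frac{t+t^3+(q-2)t^4}{1+(q-1)t^4},
    \qquad
    G_{13}=\frac{2t^2+(q-2)t^4}{1+(q-1)t^4}.
\end{equation}
Let $g=\delta_1$ and $f=\frac{G_{12}}{1+G_{13}}(\delta_2+\delta_4)$.  Then
$Gf=Gg$ on $\supp f$, and
\begin{equation}
    (Gf)_3-(Gg)_3=\frac{2G_{12}^2}{1+G_{13}}-G_{13}=(2-q)t^4+O(t^5).
\end{equation}
Therefore domination with constant $1$ is false for every $q<2$, and in
particular for percolation.  For $q=2$, which is the Ising model, the difference
vanishes for all $t$.

\subsubsection{Open problems}

\begin{enumerate}
\item
Determine the best constant in \eqref{e:dom}.  It lies in $[1,2]$, and by
Lemma~\ref{lem:equiv} it equals $1$ if and only if \eqref{e:M} holds for all
Ising ferromagnets.
\item
Prove \eqref{e:OZ} for the Ising and $\varphi^4$ models.  In the notation of
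Section~\ref{sec:pfexact}, the mixed derivatives of $\log F$ have the right sign
for the $\varphi^4$ model, but the diagonal ones do not.
\item
Extend Theorem~\ref{thm:dom} to the truncated two-point function in a magnetic
field, or to the random-cluster model with $q\neq2$.  In both cases the identity
\eqref{e:first} is lost.
\end{enumerate}

\section{Random currents}
\label{sec:currents}

In Sections~\ref{sec:switch}--\ref{sec:moments}, the set $\Lambda$ is finite.

\subsection{Definitions and the switching lemma}
\label{sec:switch}

A \emph{current} $n$ assigns an integer $n_e\ge0$ to each unordered pair $e$ of
distinct points of $\Lambda$.  Its weight is $w(n)=\prod_e J_e^{n_e}/n_e!$, and
its set of \emph{sources} $\partial n$ consists of those $x$ for which
$\sum_{e\ni x}n_e$ is odd.  We write $xy$ for the symmetric difference
$\{x\}\triangle\{y\}$, which is empty if $x=y$.  With
$Z=\sum_{\partial n=\varnothing}w(n)$, expansion of the exponential gives
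\begin{equation}
\label{e:rc}
    G_{xy}=\frac1Z\sum_{\partial n=xy}w(n).
\end{equation}

For $A,B\subset\Lambda$, we define a finite measure on pairs of currents by
\begin{equation}
    \Q^{A,B}(n_1,n_2)=Z^{-2}\,w(n_1)w(n_2)\,\1_{\partial n_1=A}\,\1_{\partial n_2=B}.
\end{equation}
The total mass of $\Q^{xy,uv}$ is $G_{xy}G_{uv}$.  In particular,
$\Q^{\varnothing,\varnothing}$ is a probability measure.  Let $\Ccal(x)$ be the
set of vertices, including $x$, that are joined to $x$ by a path of pairs $e$
with $(n_1+n_2)_e>0$.  If either current has sources $xy$, then $y\in\Ccal(x)$.

The \emph{switching lemma} \cite{GHS70,Aize82} states that, for every event $E$
determined by $n_1+n_2$,
\begin{equation}
\label{e:switch}
    \Q^{A,B}\big(E,\ z\in\Ccal(y)\big)
    =\Q^{A\triangle yz,\,B\triangle yz}\big(E,\ z\in\Ccal(y)\big).
\end{equation}

\subsection{Moments of the cluster}
\label{sec:moments}

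The identity in the next lemma is standard, and the inequality is
\cite[Proposition~A.3]{AD21}.

\begin{lemma}
\label{lem:moments}
For all $x,y,z,z'\in\Lambda$, not necessarily distinct,
\begin{align}
\label{e:first}
    \Q^{xy,\varnothing}\big(z\in\Ccal(y)\big)&=G_{xz}G_{zy},
    \\
\label{e:second}
    \Q^{xy,\varnothing}\big(z,z'\in\Ccal(y)\big)
    &\le G_{xz}G_{zz'}G_{z'y}+G_{xz'}G_{z'z}G_{zy}.
\end{align}
\end{lemma}

\begin{proof}
Under $\Q^{xz,zy}$, the points $x,y,z$ lie in the same cluster.  Therefore
\eqref{e:switch} gives \eqref{e:first}, and it also gives
\begin{equation}
\label{e:sw2}
    \Q^{xy,\varnothing}\big(z,z'\in\Ccal(y)\big)
    =G_{xz}G_{zy}-\Q^{xz,zy}\big(z\notin\Ccal(z')\big).
\end{equation}

For $S\subset\Lambda$, let $G^S$ be the two-point function of the model on
$\Lambda\setminus S$, with $G^S_{uv}=0$ if $u\in S$ or $v\in S$.  Let $z'\in S$.
The event $\Ccal(z')=S$ states that both currents vanish on all pairs joining $S$
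to its complement, and that $n_1+n_2$ connects $S$.  It imposes no condition on
pairs in $\Lambda\setminus S$.  If $x,y,z\notin S$, then summation over the
currents in $\Lambda\setminus S$, together with \eqref{e:rc}, gives
\begin{equation}
    \Q^{xz,zy}\big(\Ccal(z')=S\big)
    =\Q^{\varnothing,\varnothing}\big(\Ccal(z')=S\big)\,G^S_{xz}G^S_{zy}.
\end{equation}
If $z\notin S$ but $x\in S$ or $y\in S$, then both sides are zero.  Let $\Ex$
denote expectation over $S=\Ccal(z')$ under $\Q^{\varnothing,\varnothing}$.
Summation over $S\not\ni z$ gives
\begin{equation}
\label{e:off}
    \Q^{xz,zy}\big(z\notin\Ccal(z')\big)=\Ex\big[G^S_{xz}G^S_{zy}\big].
\end{equation}
We set $y=z$ in \eqref{e:off} and use \eqref{e:first}, to see that for all $x,z$,
\begin{equation}
\label{e:schur}
    \Ex\big[G_{xz}-G^S_{xz}\big]
    =\Q^{xz,\varnothing}\big(z'\in\Ccal(z)\big)=G_{xz'}G_{z'z}.
\end{equation}

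By the Griffiths inequality, $(G_{xz}-G^S_{xz})(G_{zy}-G^S_{zy})\ge0$.
Equivalently,
\begin{equation}
    G_{xz}G_{zy}-G^S_{xz}G^S_{zy}
    \le G_{xz}\big(G_{zy}-G^S_{zy}\big)+\big(G_{xz}-G^S_{xz}\big)G_{zy}.
\end{equation}
Now we take the expectation.  By \eqref{e:sw2} and \eqref{e:off}, the left-hand
side becomes the left-hand side of \eqref{e:second}.  By \eqref{e:schur}, the
right-hand side becomes the right-hand side of \eqref{e:second}.
\end{proof}

\subsection{A quadratic inequality}

We identify a function $v$ on $\Lambda$ with the operator of multiplication by
$v$.

\begin{prop}
\label{prop:quad}
Let $\Lambda$ be finite or countable.  Let $g,v\ge0$, with $Gg$ finite and $v$ of
finite support.  Then, for every $y\in\Lambda$,
\begin{equation}
\label{e:quad}
    (GvGg)_y^2\le 2\,(Gg)_y\,(GvGvGg)_y.
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $\Lambda$ is finite.  Let
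\begin{equation}
    \Q=\sum_x g_x\,\Q^{xy,\varnothing},
    \qquad
    X=\sum_{z\in\Ccal(y)}v_z.
\end{equation}
The total mass of $\Q$ is $(Gg)_y$.  By Lemma~\ref{lem:moments},
\begin{equation}
    \int X\,d\Q=(GvGg)_y,
    \qquad
    \int X^2\,d\Q\le 2\,(GvGvGg)_y.
\end{equation}
Then \eqref{e:quad} is the Cauchy--Schwarz inequality.  For countable $\Lambda$,
we apply this to an increasing sequence of finite subsets.  Each of the three
factors in \eqref{e:quad} converges to its infinite-volume value, by monotone
convergence.
\end{proof}

\section{Proof of Theorem~\ref{thm:dom}}
\label{sec:pfdom}

\subsection{Domination and balayage}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Let $u=Gg$.

(i) The hypothesis remains true if $f$ is replaced by its restriction to a finite
set.  By monotone convergence, we may therefore assume that $f$ has finite
support.  Since $G_{zz}=1$, on $\supp f$ we have $u\ge Gf\ge f>0$.  Let $v=f/u$
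on $\supp f$, and let $v=0$ elsewhere.  Then $vu=f$, so $GvGg=Gf$.  By
hypothesis,
\begin{equation}
    v\,Gf\le vu=f,
    \qquad\text{and hence}\qquad
    GvGvGg=Gv\,Gf\le Gf.
\end{equation}
Proposition~\ref{prop:quad} now gives $(Gf)_y^2\le 2u_y(Gf)_y$, which is
\eqref{e:dom}.

(ii) We use the classical variational construction of Gauss and Frostman.  For
$f\ge0$ supported in $A$, let
\begin{equation}
    \mathcal E(f)=\tfrac12\sum_{x,y\in A}f_xG_{xy}f_y-\sum_{x\in A}f_xu_x.
\end{equation}
Since $G$ has nonnegative entries and positive diagonal, $\mathcal E(f)\to\infty$
as $|f|\to\infty$, so there is a minimiser $f$.  Its partial derivatives
$(Gf)_z-u_z$ are nonnegative for all $z\in A$, and they vanish when $f_z>0$.
Thus $Gf\ge u$ on $A$, with equality on $\supp f$.  Part (i) gives $Gf\le2u$ on
$\Lambda$.
\end{proof}

\subsection{Relation with the sign of the inverse}

The following fact is well known in potential theory \cite{DMS14}.  We include
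the short proof.

\begin{lemma}
\label{lem:equiv}
Let $\Lambda$ be finite, and let $G$ be a symmetric positive definite matrix with
nonnegative entries.  Then \eqref{e:M} holds if and only if, for all $f,g\ge0$,
the inequality $Gf\le Gg$ on $\supp f$ implies $Gf\le Gg$ on $\Lambda$.
\end{lemma}

\begin{proof}
Assume \eqref{e:M} and that $Gf\le Gg$ on $\supp f$.  Let $h=G(g-f)$, with
positive and negative parts $h^\pm$.  Then $h^-$ vanishes on $\supp f$, so
$(h^-,G^{-1}h)=(h^-,g)\ge0$.  Since $h^+$ and $h^-$ have disjoint supports,
\eqref{e:M} gives $(h^-,G^{-1}h^+)\le0$.  Therefore $(h^-,G^{-1}h^-)\le0$, and
$h^-=0$.

Conversely, assume domination with constant $1$, and fix $x$.  The construction
in the proof of Theorem~\ref{thm:dom}(ii), with $g=\delta_x$ and
$A=\Lambda\setminus\{x\}$, produces $f\ge0$ supported in $A$, with
$Gf=G\delta_x$ on $A$.  Hence $G(\delta_x-f)=c\,\delta_x$, where
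$c=(\delta_x-f,G(\delta_x-f))>0$.  It follows that
$(G^{-1})_{yx}=-f_y/c\le0$ for $y\neq x$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Zd}}
\label{sec:pfZd}

\subsection{A maximum principle for the tilted two-point function}

Let $G_\mu(x)=G(x)e^{\mu\cdot x}$.  For $S\subset\Zd$, let
$S-S=\{x-x':x,x'\in S\}$.  The next lemma shows that the mass of $G_\mu$ on a
distant set is controlled by its mass on a set of similar shape at the origin.

\begin{lemma}
\label{lem:tilt}
For every $\mu\in\Wcal$ and every $S\subset\Zd$,
\begin{equation}
\label{e:tilt}
    \sum_{x\in S}G_\mu(x)\le 2\sum_{x\in S-S}G_\mu(x).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $S$ is not empty.  Let $\chi_\mu=\sum_xG_\mu(x)$ and
$M=\sum_{x\in S-S}G_\mu(x)$.  Both are positive and finite.  We set
\begin{equation}
    g_z=\frac{M}{\chi_\mu}\,e^{-\mu\cdot z},
    \qquad
    f_z=e^{-\mu\cdot z}\,\1_{-z\in S}.
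\end{equation}
By translation invariance,
\begin{equation}
    (Gg)_y=Me^{-\mu\cdot y},
    \qquad
    (Gf)_y=e^{-\mu\cdot y}\sum_{x\in S}G_\mu(y+x).
\end{equation}
If $y\in\supp f=-S$, then $y+S\subset S-S$, so $(Gf)_y\le(Gg)_y$.  The conclusion
of Theorem~\ref{thm:dom}(i), evaluated at $y=0$, is \eqref{e:tilt}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Zd}}

We use the covering bound
\begin{equation}
\label{e:cover}
    |B_r|\le(2r+1)^d\,|B_1| \qquad (r\ge0).
\end{equation}
To prove it, choose a maximal subset of $B_r$ whose points have mutual
$|\cdot|_*$-distances greater than $1$.  The balls in $\R^d$ of radius $\frac12$
about these points are disjoint and lie in the ball of radius $r+\frac12$, so
there are at most $(2r+1)^d$ points.  By maximality, the translates of $B_1$ by
these points cover $B_r$.

\begin{proof}[Proof of Theorem~\ref{thm:Zd}]
\emph{Proof of \eqref{e:tail}.}
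Let $S=\{x:s\le\mu\cdot x<s+1\}$.  Then $\mu\cdot x<1$ on $S-S$, so by
Lemma~\ref{lem:tilt},
\begin{equation}
    \sum_{x\in S}G(x)\le e^{-s}\sum_{x\in S}G_\mu(x)\le 2e\,\chi\,e^{-s}.
\end{equation}
We sum over $s=t,t+1,\ldots$, and use $2e/(1-e^{-1})<9$.

\smallskip\noindent
\emph{Proof of \eqref{e:fisher}.}
Let $S=y+B_1$, so that $S-S\subset B_2$.  Since $|\mu\cdot x|\le|x|_*$ for
$\mu\in\Wcal$, Lemma~\ref{lem:tilt} gives
$e^{\mu\cdot y-1}\sum_{x\in S}G(x)\le2e^2\sum_{x\in B_2}G(x)$.  We take the
supremum over $\mu\in\Wcal$, and obtain
\begin{equation}
\label{e:box}
    \sum_{x\in y+B_1}G(x)\le 2e^3\,e^{-|y|_*}\sum_{x\in B_2}G(x).
\end{equation}
Each $x$ lies in $y+B_1$ for exactly $|B_1|$ values of $y\in\Zd$, and for these
values $|x|_*\le|y|_*+1$.  Therefore,
\begin{equation}
    |B_1|\sum_xe^{|x|_*/2}G(x)
    \le 2e^{7/2}\sum_{y\in\Zd}e^{-|y|_*/2}\sum_{x\in B_2}G(x).
\end{equation}
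By \eqref{e:cover}, the sum over $y$ is at most
$|B_1|\sum_{j\ge1}(2j+1)^de^{-(j-1)/2}$.  This gives the second inequality in
\eqref{e:fisher}, and the first is trivial.

\smallskip\noindent
\emph{Proof of \eqref{e:GJ}.}
By \cite{Aize82}, for each way of dividing $\{1,2,3,4\}$ into two pairs
$\{i,j\}$ and $\{k,l\}$,
\begin{equation}
\label{e:U4}
    |U_4(x_1,x_2,x_3,x_4)|\le 2\,G(x_i-x_j)\,G(x_k-x_l).
\end{equation}
We use a pair $\{i,j\}$ for which $|x_i-x_j|_*$ is maximal.  There are six
possibilities for this pair.  By translation invariance, in the sum defining
$\chi_4$ we may place $x_i$ at the origin.  Given $x_j=x$, the point $x_k$ lies
in $B_{|x|_*}$, and the sum over $x_l$ contributes at most $\chi$.  With
\eqref{e:cover}, this gives
\begin{equation}
    \chi_4\le12\,\chi\,|B_1|\sum_x(2|x|_*+1)^d\,G(x).
\end{equation}
By \eqref{e:fisher}, the last sum is at most a $d$-dependent multiple of $\chi$.
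We increase $C_d$ if necessary to obtain \eqref{e:GJ}.
\end{proof}

\section{Proof of Theorem~\ref{thm:exact}}
\label{sec:pfexact}

Throughout this section, $\Lambda$ is finite.

\subsection{A renewal equation for attractive walks}

For $T\ge0$, let $\Pcal^T_{xy}$ be the measure on right-continuous piecewise
constant paths $X:[0,T]\to\Lambda$ which gives weight
$\prod_{i=1}^mJ_{x_{i-1}x_i}\,dt_i$ to the path that visits
$x=x_0,x_1,\ldots,x_m=y$ with jump times $t_1<\cdots<t_m$.  Cutting a path at
time $S$ identifies $\Pcal^{S+T}_{xy}$ with
$\sum_z\Pcal^S_{xz}\otimes\Pcal^T_{zy}$.  The \emph{local time}
$L_{s,t}\in[0,\infty)^\Lambda$ has components $\int_s^t\1_{X_r=z}\,dr$.  For
$b\in\R^\Lambda$, the Dyson series gives
\begin{equation}
\label{e:FK}
    \int e^{-b\cdot L_{0,T}}\,d\Pcal^T_{xy}=\big(e^{-T(\diag(b)-J)}\big)_{xy}.
\end{equation}
Given $F:[0,\infty)^\Lambda\to(0,\infty)$, we define
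\begin{equation}
\label{e:GF}
    G^F_{xy}=\int_0^\infty dT\int F(L_{0,T})\,d\Pcal^T_{xy}.
\end{equation}

\begin{prop}
\label{prop:renewal}
Suppose that $F$ is $C^2$, that $F(0)=1$, that $G^F$ is finite, and that
\begin{equation}
\label{e:super}
    \partial_x\partial_y\log F(\ell)\ge0
    \qquad\text{for all $x,y\in\Lambda$ (including $x=y$) and all $\ell$.}
\end{equation}
Let $b_x=-\partial_xF(0)$.  Then $G^F$ is invertible, and
$(G^F)^{-1}=\diag(b)-J-\Pi$ for a matrix $\Pi$ with nonnegative entries.
\end{prop}

\begin{proof}
Let $h=\log F$.  For a fixed path $X$, and for $s<t$, let
\begin{equation}
    k(s,t)=(\partial_{X_s}\partial_{X_t}h)(L_{s,t})\ge0.
\end{equation}
By two applications of the fundamental theorem of calculus,
\begin{equation}
    h(L_{0,T})=\int_0^T(\partial_{X_t}h)(L_{0,t})\,dt
    =-b\cdot L_{0,T}+\int_0^T dt\int_0^t ds\,k(s,t).
\end{equation}
Therefore,
\begin{equation}
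\label{e:FW}
    F(L_{0,T})=e^{-b\cdot L_{0,T}}\,W(0,T),
    \qquad
    W(r,r')=\exp\iint_{r<s<t<r'}k(s,t)\,ds\,dt.
\end{equation}

Let $\rho$ be the measure on finite families of intervals
$[s_1,t_1],\ldots,[s_m,t_m]$ given by
$\frac1{m!}\prod_ik(s_i,t_i)\,ds_i\,dt_i$.  The empty family has weight $1$.  By
expansion of the exponential, $W(r,r')$ is the $\rho$-measure of the set of
families contained in $(r,r')$.  Almost everywhere, all endpoints in a family are
distinct.

Given a nonempty family in $(0,T)$, let $[r,r']$ be the leftmost connected
component of its union.  The intervals that are not in this component form an
arbitrary family in $(r',T)$.  For the component itself there are two cases.
Either $[r,r']$ belongs to the family, and the other intervals of the component
form an arbitrary family in $(r,r')$.  Or the family contains two distinct
intervals $[r,t]$ and $[s,r']$, and the other intervals of the component form a
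family in $(r,r')$ which together with these two covers $[r,r']$.  Let
$\Gamma(r,r';s,t)\ge0$ be the $\rho$-measure of the set of such covering
families, and let
\begin{equation}
    c(r,r')=k(r,r')\,W(r,r')
    +\int_r^{r'}\!\!\int_r^{r'}k(r,t)\,k(s,r')\,\Gamma(r,r';s,t)\,ds\,dt.
\end{equation}
We have shown that
\begin{equation}
\label{e:Wrenew}
    W(0,T)=1+\iint_{0<r<r'<T}c(r,r')\,W(r',T)\,dr\,dr'.
\end{equation}
The function $c(r,r')$ is nonnegative.  It depends only on the restriction of $X$
to $[r,r']$, and it is unchanged when this piece of the path is shifted in time.
The same is true of $W(r,r')$.

We define, with values in $[0,\infty]$,
\begin{equation}
    G^0_{xy}=\int_0^\infty dT\int e^{-b\cdot L_{0,T}}\,d\Pcal^T_{xy},
    \qquad
    \Pi_{xy}=\int_0^\infty dT\int e^{-b\cdot L_{0,T}}\,c(0,T)\,d\Pcal^T_{xy}.
\end{equation}
We insert \eqref{e:FW} and \eqref{e:Wrenew} into \eqref{e:GF}, and cut the path
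at times $r$ and $r'$.  All integrands are nonnegative, so Tonelli's theorem
gives
\begin{equation}
\label{e:Dyson}
    G^F=G^0+G^0\,\Pi\,G^F.
\end{equation}
Since $G^F$ is finite, so is $G^0$.  Since $G^0$ and $G^F$ have positive diagonal
entries, $\Pi$ is also finite.  By \eqref{e:FK}, the finiteness of $G^0$ implies
that $\diag(b)-J$ is positive definite, with inverse $G^0$.  Multiplication of
\eqref{e:Dyson} by $\diag(b)-J$ gives $(\diag(b)-J-\Pi)G^F=I$.
\end{proof}

\subsection{Random walk representation for the spin model}

For the model \eqref{e:Gspin}, and for $\ell\in[0,\infty)^\Lambda$, let
\begin{equation}
    d\nu_\ell
    =e^{\frac12\sum_{u,v}J_{uv}\varphi_u\cdot\varphi_v-\sum_uU_u(\tau_u+\ell_u)}\,d\varphi,
    \qquad
    Z(\ell)=\int d\nu_\ell.
\end{equation}
Since $U_u'\ge a_u$, we have $\nu_\ell\le e^{-a\cdot\ell}\nu_0$, and $\nu_0$ is
dominated by a multiple of a Gaussian measure.  The next lemma is the
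representation of Brydges, Fr\"ohlich and Spencer \cite{BFS82}.

\begin{lemma}
\label{lem:BFS}
The matrix \eqref{e:Gspin} is equal to $G^F$, with $F(\ell)=Z(\ell)/Z(0)$.
\end{lemma}

\begin{proof}
Let $H_{xy}(\ell)=\int\varphi^1_x\varphi^1_y\,d\nu_\ell$.  We use
\begin{equation}
    \varphi^1_x\,e^{-U_x(\tau_x+\ell_x)}
    =-\frac{\partial}{\partial\varphi^1_x}\int_0^\infty e^{-U_x(\tau_x+\ell_x+t)}\,dt,
\end{equation}
and integrate by parts, to obtain
\begin{equation}
    H_{xy}(\ell)=\int_0^\infty
    \Big(\delta_{xy}\,Z(\ell+t\delta_x)+\sum_zJ_{xz}\,H_{zy}(\ell+t\delta_x)\Big)dt.
\end{equation}
Iteration of this identity, starting from $\ell=0$, generates the series for
$Z(0)G^F_{xy}$, with the variables $t$ as the holding times of the path.  Since
$|H_{zy}(\ell)|\le Ce^{-a\cdot\ell}$, the remainder after $N$ steps is at most
$C\sum_z\big((\diag(a)^{-1}J)^N\big)_{xz}$.  The matrix $\diag(a)^{-1}J$ has
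nonnegative entries, and its eigenvalues are real and less than $1$ because
$\diag(a)-J$ is positive definite.  By the Perron--Frobenius theorem its spectral
radius is less than $1$, so the remainder goes to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We verify the hypotheses of Proposition~\ref{prop:renewal}.  In both models we
will have $F(0)=1$ and $F(\ell)\le e^{-a\cdot\ell}$, so $G^F$ is finite by
\eqref{e:FK}.

\smallskip\noindent
\emph{Random potential.}
By \eqref{e:FK}, the matrix \eqref{e:Gann} is $G^F$ with
$F(\ell)=\Ex\,e^{-\ell\cdot V}$.  This function is smooth, and
\begin{equation}
    \partial_x\partial_y\log F(\ell)=\Cov_\ell(V_x,V_y),
\end{equation}
where the covariance is for the law of $V$ tilted by $e^{-\ell\cdot V}$.  The
tilt is a product of one-site factors, so the tilted law also obeys the lattice
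condition.  The covariance is therefore nonnegative, by the FKG inequality
\cite{FKG71,KR80}.

\smallskip\noindent
\emph{Spins with concave potential.}
We use Lemma~\ref{lem:BFS}.  Since $U_x'$ and $U_x''$ are bounded, $F$ is $C^2$.
With expectations taken in the normalised measure $\nu_\ell/Z(\ell)$,
\begin{equation}
\label{e:hess}
    \partial_x\partial_y\log F(\ell)
    =\Cov_\ell\big(U_x'(\tau_x+\ell_x),\,U_y'(\tau_y+\ell_y)\big)
    -\delta_{xy}\,\big\langle U_x''(\tau_x+\ell_x)\big\rangle_\ell.
\end{equation}
The last term, with its minus sign, is nonnegative by concavity.  Ginibre's
inequality \cite{Gini70} states in particular that, for a ferromagnet with
$n\in\{1,2\}$ components and $O(n)$-invariant single-site measures, bounded
increasing functions of $|\varphi_x|$ and of $|\varphi_y|$ have nonnegative
covariance.  By concavity, both arguments of the covariance in \eqref{e:hess} are
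bounded decreasing functions of this kind.  Their covariance is therefore
nonnegative, and \eqref{e:super} holds.

\smallskip
In both cases, Proposition~\ref{prop:renewal} gives \eqref{e:OZ}.  The matrix $G$
is symmetric and positive definite, with nonnegative entries.  Thus
Lemma~\ref{lem:equiv} gives domination with constant $1$, and the proof of
Theorem~\ref{thm:dom}(ii) gives balayage with constant $1$.  For a
translation-invariant model on a torus, $G^{-1}$ is symmetric and translation
invariant, and \eqref{e:IR} follows by taking its Fourier transform.
\end{proof}

\end{document}
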